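# Prime orbit theorems and holonomies for complex Hénon maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the saddle orbits of every hyperbolic complex Hénon map, ordered by their unstable multipliers, obey a prime number theorem with a power saving. There is no exceptional map and no restriction on the Jacobian. The arguments of the multipliers equidistribute with a power saving, unless an explicit obstruction is present. Both results hold on every basic set of an arbitrary Hénon map. They follow from a zero-free half plane for zeta functions twisted by characters of the circle.

## 1. Introduction

The periodic orbits of a chaotic system are often distributed like the primes, and the error in counting them is governed by the zeros of a zeta function. For hyperbolic rational maps, Oh and Winter [OW] obtained a power saving, both for the count and for the distribution of holonomies. We solve the corresponding problem for polynomial automorphisms of $\mathbb C^2$.

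A *Hénon map* $f$ is a finite composition of maps $(x,y)\mapsto(y,p(y)-bx)$ with $\deg p\ge2$ and $b\ne0$. Every polynomial automorphism of positive entropy is conjugate to one [FM]. Its Jacobian is a constant $a$. A *basic set* $\Lambda$ is an infinite, compact, transitive, locally maximal hyperbolic set of saddle type. If $f$ is hyperbolic, its Julia set is a basic set and contains all but finitely many periodic orbits [BS].

Let $\mathcal P$ be the set of primitive periodic orbits in $\Lambda$. An orbit $\hat p$ of period $n$ has an unstable multiplier $\lambda(\hat p)$ and a stable multiplier $\mu(\hat p)=a^n/\lambda(\hat p)$. Its *holonomy* is $\lambda/|\lambda|$. We call the multipliers *collinear* if there is $\vartheta\in\mathbb R$ with $\lambda(\hat p)\in e^{in\vartheta}\mathbb R$ for all $\hat p\in\mathcal P$. Let $\delta>0$ be the Hausdorff dimension of the local unstable slices of $\Lambda$, and put $\operatorname{Li}(t)=\int_2^t du/\log u$.

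**Theorem 1.1.** *Let $\Lambda$ be a basic set of a Hénon map. There is $\epsilon>0$ such that the following hold.*

1. *We have*
$$\#\{\hat p\in\mathcal P:|\lambda(\hat p)|<t\}=\operatorname{Li}(t^\delta)+O(t^{\delta-\epsilon}).$$
2. *If the multipliers are not collinear, then uniformly over arcs $I\subset S^1$ of normalized length $|I|$,*
$$\#\{\hat p\in\mathcal P:|\lambda(\hat p)|<t,\ \lambda(\hat p)/|\lambda(\hat p)|\in I\}=|I|\operatorname{Li}(t^\delta)+O(t^{\delta-\epsilon}).$$

*If $|a|<1$, collinearity is equivalent to all $\lambda(\hat p)$ being real, and also to the local unstable slices lying in straight lines of the unstable manifolds $W^u\cong\mathbb C$.*

The hypothesis in (2) is necessary; see Section 6. For a non-hyperbolic map we do not count all saddles. However, every saddle has transverse homoclinic points [BLS] and so lies in a basic set. This gives the following consequence.

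**Corollary 1.2.** *For every Hénon map there is $\epsilon>0$ such that, for large $t$, the interval $[t,t+t^{1-\epsilon}]$ contains the modulus of an unstable multiplier. If $|a|<1$ and some unstable multiplier is not real, then for large $|z|$ the disc of radius $|z|^{1-\epsilon}$ about $z$ contains an unstable multiplier.*

Parry and Pollicott [PP] give the main term in Theorem 1.1(1), provided the logarithms of the multipliers satisfy a non-lattice condition. We know of no earlier power saving for a Hénon map. The one-dimensional results are those of Naud [Na] and Oh–Winter [OW], and the last assertion of the theorem is analogous to a theorem of Eremenko and van Strien [EvS]. Stoyanov [St] treats Axiom A flows under regularity and non-integrability hypotheses, and Tsujii and Zhang [TZ] treat three-dimensional Anosov flows. For Hénon maps, recent work concerns the rigidity of multipliers [CD1, CD2] and quantitative equidistribution of the points of a given period [DDK].

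For $\ell\in\mathbb Z$, define
$$\zeta(s,\ell)=\prod_{\hat p\in\mathcal P}\Big(1-\big(\lambda(\hat p)/|\lambda(\hat p)|\big)^\ell|\lambda(\hat p)|^{-s}\Big)^{-1},\qquad\Re s>\delta.$$

**Theorem 1.3.** *There is $\epsilon>0$ such that:*

1. *$\zeta(s,0)$ is holomorphic and has no zeros on $\Re s>\delta-\epsilon$, apart from a simple pole at $\delta$;*
2. *if the multipliers are not collinear, every $\zeta(s,\ell)$ with $\ell\neq0$ is holomorphic and has no zeros there.*

### 1.1. On the proof

We use the central idea of [OW]. The frequencies $\Im s$ and $\ell$ are the two components of one character of $\mathbb C^*$. A non-zero complex derivative and non-concentration of the slices then make every such character oscillate, and Dolgopyat's method [Do] turns this oscillation into a spectral gap.

Two things change in dimension two. There is no holomorphic quotient map, so the monodromy proof of non-local-integrability (NLI) in [OW] is unavailable. Also, when $|a|=1$ the multiplier cocycle need not be Lipschitz. The steps are as follows.

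1. If NLI fails, an expansion along homoclinic orbits produces an invariant foliation or connection on a grid of leaves.
2. This structure extends holomorphically off the grid, and the Green function rules it out (Section 3).
3. We find the exact scale of oscillation on each cylinder and prove that it is doubling (Section 4).
4. We run Dolgopyat's argument at that scale (Section 5).

Adapted scales, and the dichotomy between regular and irregular transverse data, come from [TZ]. The borderline regularity for $|a|=1$ is familiar from Hurder and Katok [HK]. Lemma 3.2 is a version for Cantor sets of the separate analyticity results of Siciak [Sic] and de la Llave [Ll]. Cantat and Dujardin [CD1] excluded invariant foliations and rational affine structures defined on all of $\mathbb C^2$; we need to exclude local ones.

## 2. Hénon maps and Ruelle operators

### 2.1. The Green function

Let $d=\deg f$, and let $K^\pm$ be the sets of points with bounded forward and backward orbits. We use the following facts from [BS, HO].

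The function $G=\lim d^{-n}\log^+\|f^{-n}\|$ is continuous and plurisubharmonic. It satisfies $G\circ f=G/d$ and vanishes exactly on $K^-$. Elsewhere it is pluriharmonic without critical points. The set $K^+$ accumulates at one point of the line at infinity, and near that point $G=\log\|\cdot\|+O(1)$. Hence $G$ is proper on $K^+$, and the gradient estimate for harmonic functions gives
$$\|\partial G\|\le Ce^{-G}\quad\text{on }K^+\cap\{G\ge1\}.\tag{2.1}$$
By Liouville's theorem, $G$ does not vanish identically on the stable manifold of a saddle.

### 2.2. Markov partitions and affine coordinates

Passing to an iterate and a component of $\Lambda$ changes neither the primitive multipliers nor their collinearity. So we assume that $f|_\Lambda$ is mixing.

Fix a Markov partition into small rectangles [Bo], with one-sided subshift $(\Sigma^+,\sigma)$ and cylinders $[W]$. For each rectangle choose affine coordinates $(x,y)$, with axes along $E^u$ and $E^s$ at one of its points. We take the unit bidisc small, but much larger than the rectangle. Using an adapted metric, $f$ is then $C^1$-close to a diagonal linear map between consecutive charts.

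The facts below are standard consequences of the graph transform and Koebe's theorem. Functions of one variable are defined and estimated on a disc somewhat larger than the unit disc, so error terms may be differentiated. The maps between leaves contract discs, so these losses do not accumulate. The constant $\theta<1$ will be increased finitely many times.

A *future* $\omega\in\Sigma^+$ determines a stable leaf $x=X_\omega(y)$. On it, $f$ induces a contraction $g_\omega$ in the variable $y$. The normalized limit of the iterated contractions is the affine coordinate $\psi_\omega$ of the leaf, with $\psi_\omega(0)=0$ and $\psi_\omega'(0)=1$. It satisfies
$$\psi_{\sigma\omega}\circ g_\omega=\mu(\omega)\psi_\omega+\text{const}.$$
Put $B_\omega=\log\psi'_\omega$ and $\lambda(\omega)=a/\mu(\omega)$. These cocycles are Hölder. Their products $\lambda_n,\mu_n$ over a period are the multipliers.

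A *past* is a finite or left-infinite word $\xi$ that may precede a given letter. An infinite past determines an unstable leaf $y=Y_\xi(x)$, with normalized affine coordinate $\phi_\xi(x)$. For a finite past, $Y_\xi$ is the image of the line $y=0$, and $\phi_\xi$ is the initial $x$-coordinate, normalized in the same way. Put $A_\xi=\log\phi'_\xi$.

If two futures share their first $n$ letters, their data differ by $O(\theta^n)$. The same is true for two pasts sharing their last $n$ letters, whichever horizontal lines they start from.

At the crossing point $(x,y)$ of the two graphs, define
$$\Theta(\xi,\omega)=-A_\xi(x)-B_\omega(y)+\log\big(1-X_\omega'(y)Y_\xi'(x)\big).\tag{2.2}$$
We may assume $|\Theta|<1/10$. The number $e^\Theta$ is the determinant of the vectors $\partial/\partial\phi_\xi$ and $\partial/\partial\psi_\omega$. This determinant equals $1$ on the initial line $y=0$, and the Jacobian is constant. Therefore, for a past $v$ of length $N$,
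$$\lambda_N(v\omega)=C_v\,e^{\Theta(v,\omega)},\tag{2.3}$$
with $C_v$ independent of $\omega$. For infinite pasts, put
$$\Delta(\xi,\xi';\omega,\omega')=\Theta(\xi,\omega')-\Theta(\xi,\omega)-\Theta(\xi',\omega')+\Theta(\xi',\omega).$$
By (2.3),
$$\Delta(\xi,\xi';v\omega,v\omega')=\Delta(\xi v,\xi'v;\omega,\omega').\tag{2.4}$$

If the multipliers are collinear, Livšic's theorem shows that $\lambda/\bar\lambda$ is cohomologous to a constant, and then $\Delta$ is real. Livšic's theorem needs only the periodic orbits that meet a given open set. So an identity $\lambda/\bar\lambda=e^{2in\vartheta}$ can be tested on the orbits that avoid the boundary of the partition.

### 2.3. Ruelle transfer operators

If $|a|>1$, replace $f$ by $f^{-1}$; the quantity to be counted becomes $1/\mu$. It therefore suffices to assume $|a|\le1$ and treat both cocycles $c=\lambda$ and $c=1/\mu$. They differ by a constant factor, so collinearity means the same for both.

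By Bowen's formula, $\delta$ is the zero of the pressure $\Pr(s)$ of $-s\log|c|$. On the space of $\theta$-Hölder functions on $\Sigma^+$, define
$$\mathcal L_{s,\ell}h(\omega)=\sum_{\sigma\omega'=\omega}|c(\omega')|^{-s}\Big(\frac{c(\omega')}{|c(\omega')|}\Big)^{\ell}h(\omega'),\qquad Q=\sqrt{(\Im s)^2+\ell^2}.$$
We say that $\ell$ is *allowed* if $\ell=0$ or the multipliers are not collinear.

**Theorem 2.1.** *There are $C,Q_0,\epsilon>0$ and $\rho<1$ such that*
$$\|\mathcal L^n_{s,\ell}\|_\theta\le CQ^2\rho^n$$
*whenever $\ell$ is allowed, $|\Re s-\delta|\le\epsilon$ and $Q\ge Q_0$.*

## 3. Non-local-integrability for Hénon maps

In this section the Jacobian is arbitrary.

### 3.1. The NLI condition

Let $p\in\Lambda$ be periodic. Choose coordinates centered at $p$ with $W^s_{\rm loc}(p)=\{x=0\}$, and let $K=\{y:(0,y)\in\Lambda\}$. For $y\in K$, the unstable leaf through $(0,y)$ has an affine parametrization
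$$t\mapsto\big(t+\tfrac12P(y)t^2+\cdots,\ y+D(y)t+\cdots\big).$$
The functions $P$ and $D$ are continuous. Let $\mathcal M$ be the set of germs at $0$ of functions on $K$ of the form $g_0+g_1D$, with $g_0,g_1$ holomorphic.

Under a local biholomorphism $(\Phi_1,\Phi_2)$ preserving $\{x=0\}$, the chain rule gives
$$D^{\rm new}\in\mathcal M,\qquad P^{\rm new}\in P/\partial_x\Phi_1+\mathcal M.\tag{3.1}$$
So the next statement does not depend on the coordinates.

**Theorem 3.1 (NLI).** *$P\notin\mathcal M$.*

It suffices to prove this for an iterate of $f$ and a horseshoe in $\Lambda$ containing $p$. For the rest of this section, $\Lambda$ is therefore coded bijectively by the full shift on $\{0,1\}$. The point $p$ is the zero sequence, with multipliers $\lambda,\mu$, and the homoclinic points are the sequences with finitely many ones. We take $W^u_{\rm loc}(p)$ as the $x$-axis and use the affine coordinate on each axis.

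### 3.2. Extension from the homoclinic grid

Fix a small bidisc chart at $p$, scaled to have radius one. The *grid* consists of the local stable and unstable leaves through homoclinic points near $p$, other than the axes. A grid leaf has *depth* $n$ if the last $1$ in its one-sided itinerary is at place $n$.

**Lemma 3.2.** *Let $F$ be a function on the grid that is holomorphic on each leaf and is $O(C^n)$ on leaves of depth $n$. Then near $p$, $F$ is the restriction of a holomorphic function.*

*Proof.* Take $m$ large. Let $x=X_j(y)$, $j\geq 0$, be the stable leaf whose itinerary is $0^m$ followed by the binary digits of $j+1$, least significant first. Define unstable leaves $y=Y_i(x)$ in the same way, with a prefix $0^{m'}$ such that $|\mu|^{m'}\asymp|\lambda|^{-m}$. All these graphs are bounded by some $r\asymp|\lambda|^{-m}$ and have small slope.

By bounded distortion, $|Y_i-Y_{i'}|\ge c^{1+\operatorname{ord}_2(i-i')}r$, with $c>0$ independent of $m$. Since $\operatorname{ord}_2(i!\,(k-i)!)\le k$,
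$$\prod_{i'\le k,\ i'\ne i}|Y_i-Y_{i'}|\ge(c^2r)^k\qquad(i\le k).$$
The same holds for the $X_j$. On the leaves of index at most $k$ we have $|F|\le M2^k$, where $M$ may depend on $m$.

Put $u_k=\prod_{i<k}(y-Y_i(x))$ and $v_l=\prod_{j<l}(x-X_j(y))$. Let $z_{ij}$ be the crossing points, and define
$$R_{kl}(F)=\sum_{i\le k,\ j\le l}\frac{F(z_{ij})}{\operatorname{Jac}(v_{l+1},u_{k+1})(z_{ij})}.$$
The unstable leaves are disjoint, so the residue theorem on each of them gives
$$R_{kl}(F)=\sum_{i\le k}\frac1{2\pi \sqrt{-1}}\oint_{|x|=1}\frac{F(x,Y_i(x))\,dx}{v_{l+1}(x,Y_i(x))\prod_{i'\le k,\,i'\ne i}(Y_i-Y_{i'})}.$$
There is a symmetric formula using the stable leaves. Taking the better of the two bounds,
$$|R_{kl}(F)|\le M'C_1^{k+l}r^{-\min(k,l)}\le M'L^{k+l},\qquad L=C_1r^{-1/2},$$
where $C_1$ is independent of $m$.

Now $R_{kl}(u_iv_j)=0$ unless $i\le k$ and $j\le l$. In that case it equals the normalized integral of $u_iv_j/(u_{k+1}v_{l+1})$ over the unit torus, so its modulus is at most $2^{k-i+l-j+2}$. The diagonal terms are $1/(1-X_l'Y_k')$, of modulus at least $1/2$. Hence the triangular system
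$$\sum_{i\le k,\ j\le l}c_{ij}R_{kl}(u_iv_j)=R_{kl}(F)$$
has a unique solution. For $L\ge100$, induction gives $|c_{kl}|\le4M'L^{k+l}$.

Choose $m$ so large that $L\ge 100$ and $3rL<1$. Then $\sum c_{ij}u_iv_j$ converges on the bidisc of radius $2r$. It has the same $R_{kl}$ as $F$, so it equals $F$ at every $z_{ij}$. By the identity theorem it equals $F$ along the leaves. ∎

### 3.3. Invariant foliations and connections

Suppose that near $p$ we are given one of the following structures:

- (a) a holomorphic foliation that contains the unstable leaves of $\Lambda$;
- (b) a torsion-free holomorphic connection for which these leaves, affinely parametrized, are geodesics.

Call the structure *invariant* if $f^n$ preserves it near $q$ whenever $q\in\Lambda$ and $f^nq$ are both close to $p$.

In case (a), take the first integral that equals $y$ on the stable axis, and let $V$ be its Hamiltonian vector field. Let $\gamma_w(t)$ be the orbit of $V$ through $(0,w)$. In case (b), write $w=(y_0,y_1)$, and let $\gamma_w(t)$ be the geodesic through $(0,y_0)$ with velocity $(1,y_1)$. In both cases $w$ ranges over a small ball $\Omega$.

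An iterate of $f$ that preserves the structure preserves this family of curves, up to affine changes of $t$. In case (a) this holds because the Jacobian is constant, and the Hamiltonian fields of two first integrals differ by a factor that is constant on leaves.

For a homoclinic point $q$ on the stable axis, let $w_q$ be the parameter of its unstable leaf.

**Lemma 3.3.** *If the structure is invariant, then either the $w_q$ lie in a proper analytic subset of $\Omega$, or $G$ is constant along every $\gamma_w$.*

*Proof.* Let $R(w)$ be the supremum of the radii $R$ such that $(t,w')\mapsto\gamma_{w'}(t)$ extends to a holomorphic map from a neighborhood of $\{|t|\le R\}\times\{w\}$ into $\{G<1\}$. The set $\{G<1\}$ is pseudoconvex. By Hartogs' theorem, $-\log R$ is plurisubharmonic or identically $-\infty$.

We have $f\gamma_w(t)=\gamma_{H(w)}(b(w)t)$, where $H$ is an invertible germ fixing $0$ and $b(0)=\lambda$. Since $f$ maps $\{G<1\}$ into itself, $R(H(w))\ge|b(w)|R(w)$. We may apply $H^{-1}$ at least $c\log(1/|w|)$ times while staying near $0$. Therefore $R(w)\ge c|w|^{-\nu}$ near $0$, for some $\nu>0$.

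Given $q$, choose $n$ such that $f^{-n}q$ is close to $p$ on the unstable axis. For $w$ near $w_q$,
$$\gamma_w(t)=f^n\gamma_{H_q(w)}\big(b_q(w)t+c_q(w)\big),$$
with $H_q,b_q,c_q$ holomorphic and $H_q(w_q)=0$. Hence $R(w)\ge c(q)|w-w_q|^{-\nu}$ near $w_q$. So the Lelong number of $-\log R$ is at least $\nu$ at every $w_q$.

By Siu's theorem [Siu], the points where a plurisubharmonic function has Lelong number at least $\nu$ form a proper analytic subset. The only other possibility is $R\equiv\infty$. Then $G\circ\gamma_w$ is subharmonic and bounded above on $\mathbb C$, hence constant. ∎

**Proposition 3.4.** *Consider a disc in a stable leaf, centered at a point of $\Lambda$. At the points of $\Lambda$ in this disc, the coordinate of the disc and the slope of $E^u$ satisfy no nontrivial analytic relation. The same holds with stable and unstable exchanged.*

*Proof.* By symmetry we prove only the first claim. Suppose there is a relation. The slices of $\Lambda$ are perfect, so on a smaller disc we can solve for the slope. There $E^u$ is the restriction of a holomorphic line field transverse to the leaf.

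*Step 1: extension to a foliation.* Pull the line field back by $f$. This gives a line field extending $E^u$ on each stable leaf of a dense family. On the leaf $\omega$, write it as the span of $e^{B_\omega}\partial_x+h_\omega\,\partial/\partial\psi_\omega$. In affine coordinates,
$$h_\omega=\frac{J}{\mu(\omega)^2}\,h_{\sigma\omega}\circ g_\omega+k_\omega,$$
where $J$ is the constant Jacobian between the two charts, and $k_\omega$ is holomorphic and uniformly bounded.

In these coordinates $g_\omega$ is affine with derivative $\mu(\omega)$. So for a large fixed $j$, this recursion contracts $j$-th derivatives, and $h_\omega^{(j)}$ is uniformly bounded. Also, $h_\omega$ is bounded on $\Lambda$, which contains $j$ uniformly separated points of the leaf. Hence $h_\omega$ is uniformly bounded.

By Montel's theorem, $E^u$ extends holomorphically along every stable leaf, with uniform bounds. Along unstable leaves it is the tangent field. Lemma 3.2, applied to its slope in a small chart, now gives a foliation as in (a). This foliation is invariant, because two holomorphic foliations that share accumulating leaves coincide.

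*Step 2: contradiction.* The $w_q$ accumulate at $0\in\mathbb C$. So Lemma 3.3 gives $\partial G(V)=0$ on the stable axis, wherever $G>0$.

Parametrize all of $W^s(p)$ affinely by $y\in\mathbb C$. The identity
$$V(y/\mu)=\lambda\,Df^{-1}V(y)$$
extends $V$ to a nowhere zero entire map $\mathbb C\to\mathbb C^2$, still with $\partial G(V)=0$. On $\{G>0\}$, define $V_0$ by $\det(V_0,\cdot)=\partial G$. Then $Df^{-1}V_0=(ad)^{-1}V_0\circ f^{-1}$. Consequently $V=kV_0$ along $W^s(p)\cap\{G>0\}$, with
$$k(y/\mu)=\lambda(ad)^{-1}k(y).$$

Fix $C_*>1+\sup_{|y|\le1}G$. For $|y|\le1$, let $n_0\le\infty$ be the first $n$ with $G(\mu^{-n}y)\ge C_*$. Up to time $n_0$, the orbit stays in the compact set $K^+\cap\{G\le dC_*\}$. Thus
$$\|V(\mu^{-n}y)\|\le C^{n+1}\qquad(n\le n_0).$$
At time $n_0$, $\|V_0\|$ is bounded below, so $|k|\le C^{n_0+1}$. By (2.1),
$$\|V(\mu^{-n}y)\|\le C^{n+1}e^{-G(\mu^{-n}y)}\qquad(n\ge n_0).$$

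So $V$ has polynomial growth and is a polynomial. If $G(y)>0$, then $G(\mu^{-n}y)=d^nG(y)$, and so $V(\mu^{-n}y)\to0$. Hence $V=0$, a contradiction. ∎

**Proposition 3.5.** *There is no connection as in (b).*

*Proof.* Suppose there is one. The difference of two such connections is a tensor that vanishes on $E^u\otimes E^u$. By Proposition 3.4 it vanishes along every stable leaf, and hence everywhere. So the connection is invariant.

The points $w_q$ are dense in the graph of $D$. By Proposition 3.4 they lie in no proper analytic subset. By Lemma 3.3, $G$ is then constant on all geodesics of small slope that start on the stable axis. This gives a critical point of $G$ in $\{G>0\}$, which is impossible. ∎

### 3.4. Proof of Theorem 3.1

*Step 1: normal form.* The resonant monomials $x^iy^j$, those with $\lambda^i\mu^j=1$, are the powers of a single monomial $\mathsf m$. Put $\mathsf m=0$ if there is no resonance. We recall Dulac's normal form. For each $k$ there are holomorphic coordinates near the two axis discs in which
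$$f(x,y)=(\lambda xe^{F_1},\ \mu ye^{F_2}),$$
where, modulo $(xy)^k$, the $F_i$ are polynomials in $\mathsf m$ without constant term.

For $k=1$, use Koenigs' theorem on the axes and a convergent product for the normal derivatives. For the induction, the error modulo $(xy)^{k+1}$ has the form $(xy)^k(r_1(x)+r_2(y))$. It is removed by a substitution $(xe^{h_1},ye^{h_2})$ that divides its Taylor coefficients by $a^k\lambda^i-1$ and $a^k\mu^j-1$. Finitely many of these divisors vanish, and they correspond to resonant terms. The others are bounded away from zero, so the series converge. Successive coordinate systems agree to increasing order along the axes. We express all jets at points of the axes in the limiting coordinates.

Put $\alpha=\lambda^{-n}$ and $\beta=\mu^n$. Along the first $n$ iterates of $(\alpha x,y)$, the product of the two coordinates is $O(\theta^n)$. The Taylor coefficients of the iterates of $\mathsf m$ are polynomials in time. Summing along the orbit gives
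$$f^n(\alpha x,y)=\big(xe^{F_{1,n}},\ \beta ye^{F_{2,n}}\big).\tag{3.2}$$
Up to $O(n^C\theta^{kn})$, the $F_{i,n}$ are polynomials in $n$ and $\mathsf m(\alpha x,y)$ that are *divisible by $n$*.

*Step 2: a formal identity.* On an affinely parametrized unstable leaf, put
$$\mathbf a=(\ddot x,\ \ddot y,\ \dot x^2,\ \dot x\dot y,\ \dot y^2)/\dot x^2.$$
Let $T$ be the set of homoclinic points $x_0\ne0$ on the unstable axis. By a *relation* we mean a holomorphic covector $\mathbf b_{x_0}$ on the germ of the stable leaf at each $x_0\in T$, such that $\mathbf a\cdot\mathbf b_{x_0}=0$ at points of $\Lambda$.

Take $y_0\in K$ and $x_0\in T$, with leaves $y=Y_{y_0}(x)$ and $x=X_{x_0}(y)$. The $n$-th image of the first leaf crosses the second at a point of $\Lambda$. Write a given relation at that point, using the variables $(x,y)$ of (3.2).

By the implicit function theorem, the left side has an asymptotic expansion in the monomials $n^k\alpha^i\beta^j$. By the divisibility in (3.2), its terms with $k=0$ are the ones we would get if $f$ were linear. That is, they form the expansion of $\mathbf a^*\cdot\mathbf b^*$ at the formal solution of
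$$y=Y_{y_0}(\alpha x),\qquad x=X_{x_0}(\beta y),\tag{3.3}$$
where, multiplying componentwise,
$$\mathbf a^*=(\alpha,\alpha^2,1,\alpha,\alpha^2)\,\mathbf a_{y_0}(\alpha x),\qquad\mathbf b^*=(1,\beta,1,\beta,\beta^2)\,\mathbf b_{x_0}(\beta y).$$

Distinct sequences $n^kz^n$ are asymptotically linearly independent. So all coefficients vanish once we collect terms with equal values of $\lambda^{-i}\mu^j$.

Choose positive integers $e_1,e_2$ such that $\lambda^{-i}\mu^j$ determines $ie_1+je_2$. If there is a resonance, take $e_1/e_2=-\log|\lambda|/\log|\mu|$, which is rational. Otherwise any choice works. Substitute $\alpha=\tau^{e_1}$ and $\beta=\tau^{e_2}$. Then $\mathbf a^*\cdot\mathbf b^*=0$ at the solution of (3.3), as a formal series in $\tau$.

*Step 3: separation of variables.* Let $\mathcal A$ and $\mathcal B$ be the algebras of functions on $K$ and on $T$, modulo functions of finite support. They are algebras over $\mathbb C(y_0)$ and $\mathbb C(x_0)$, respectively. Put
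$$M^u=\big(\mathcal A\otimes_{\mathbb C(y_0)}\mathbb C(x,y_0)\big)((\tau)),\qquad M^s=\big(\mathcal B\otimes_{\mathbb C(x_0)}\mathbb C(x_0,y)\big)((\tau)).$$
The two equations in (3.3) make these into algebras over the field $\mathbb K=\mathbb C(x,y)((\tau))$. Evaluation at the solution of (3.3) maps both algebras, compatibly with $\mathbb K$, into
$$M=\big(\mathcal A\otimes_{\mathbb C(y_0)}\mathbb C(x_0,y_0)\otimes_{\mathbb C(x_0)}\mathcal B\big)((\tau)).$$
The identity of Step 2 holds in $M$, since its coefficients are finite sums of products of a function of $y_0$ and a function of $x_0$.

We claim that $M^u\otimes_{\mathbb K}M^s\to M$ is injective. The field $\mathbb K$ is complete and discretely valued. Hence a finite-dimensional subspace of $M^u$ has a basis $a_1,\dots,a_j$ of order zero whose leading terms are linearly independent over $\mathbb C(x,y_0)$. Suppose $\sum a_ib_i=0$ in $M$, with $b_i\in M^s$ not all zero. The terms of lowest order give a nontrivial relation in a tensor product over the field $\mathbb C(x_0,y_0)$, with independent first factors. This is impossible, and the claim follows.

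Let $E\subset\mathbb K^5$ be the smallest subspace with $\mathbf a^*\in E\otimes M^u$. By the claim, **$\mathbf b^*$ annihilates $E$ for every relation $\mathbf b$.**

By Proposition 3.4, the functions $1,D,D^2$ are linearly independent over $\mathbb C(y_0)$. Up to powers of $\tau$, they are the leading terms of the last three entries of $\mathbf a^*$. So $E$ projects onto the last three coordinates of $\mathbb K^5$.

*Step 4: construction of a connection.* Assume that $P=g_0+g_1D$. Put
$$\chi=e(y)\big(x-\tfrac12g_0(y)x^2\big),\qquad e'/e=-g_1/2,\quad e(0)=1.$$
The second derivative of $\chi$ along each unstable leaf vanishes where the leaf crosses the stable axis. Pulling $\chi$ back by iterates of $f$ therefore gives a relation
$$\mathbf b=(\chi_x,\ \chi_y,\ \chi_{xx},\ 2\chi_{xy},\ \chi_{yy})/\chi_x.$$
Its first two entries are $1$ and $-X_{x_0}'$.

Suppose $E$ contained a nonzero vector $(c_0,c_1,0,0,0)$. Then $X'_{x_0}(\beta y)$ would lie in $\mathbb K$. Its constant term is the slope of $E^s$. This slope would be a rational function of $x_0$ off a finite subset of $T$, contradicting Proposition 3.4. Hence $E$ is a graph over the last three coordinates.

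It follows that the first two entries of $\mathbf a_{y_0}(\alpha x)$ are $\mathbb K$-linear combinations of the last three. Take constant terms and use the independence of $1,D,D^2$. We find that the first two entries of $\mathbf a_{y_0}(0)$ are combinations of $1,D,D^2$ with coefficients rational in $y_0$. In other words, there are meromorphic Christoffel symbols $\Gamma$ along the stable axis such that the unstable leaves satisfy the geodesic equation at all but finitely many crossings.

By Proposition 3.4, such symbols are unique, so they are $f$-invariant. Their poles form a discrete invariant set, so the only possible pole is $p$. By continuity, the geodesic equation holds at every crossing other than $p$. Extend $\Gamma$ to $W^s(p)\setminus\{p\}$ by invariance.

On the stable leaves through $T$, the two components of the geodesic equation are relations whose first two entries are $(1,0)$ and $(0,1)$. Both annihilate the graph $E$, so their other entries lie in $\mathbb K$. Take constant terms again. Off a finite set, $\Gamma|_T$ is then the restriction of meromorphic symbols along the unstable axis.

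These symbols are invariant, since they are invariant at infinitely many points of a compact annulus. So they have no pole except possibly at $p$, and they agree with $\Gamma$ on all of $T$. Extend them to $W^u(p)\setminus\{p\}$ by invariance.

We now have Christoffel symbols on the grid that are holomorphic on every leaf and agree at the crossings. On a leaf of depth $n$, they come from a fixed compact part of a punctured axis by $O(n)$ iterates. So they are $O(C^n)$. By Lemma 3.2 they extend to a holomorphic connection near $p$.

Every nearby unstable leaf satisfies the geodesic equation at infinitely many accumulating crossings, so it is a geodesic. This contradicts Proposition 3.5. ∎

## 4. Non-concentration and doubling

We return to the original basic set and assume $|a|\le1$.

### 4.1. The scale of a cylinder

For a word $W$, put
$$\alpha(W)=\sup_{[W]}|\lambda_{|W|}|^{-1},\qquad S(W)=\alpha(W)+\sup_{\omega,\omega'\in[W]}\|B_{\omega'}-B_\omega\|_\infty.$$
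By bounded distortion, $\alpha(vW)\asymp\alpha(v)\alpha(W)$.

For an infinite past $\xi$, let $Z_\xi\subset\mathbb C$ be the set of values of $\phi_\xi$ at the crossings with stable leaves. This is the unstable slice in its affine coordinate. It depends continuously on $\xi$, and its diameter is bounded below. The same is true of the stable slices.

Fix $\omega\in[W]$, where $W=\omega_0\dots\omega_n$. Fix also an infinite past $\xi_0$ of $\omega_n$ that ends in $\omega_0\dots\omega_{n-1}$. For $\omega'\in[W]$, let $z=z(\omega')$ be the difference between the values of $\phi_{\xi_0}$ at the leaves $\sigma^n\omega'$ and $\sigma^n\omega$. Thus $z$ ranges over a translate of $Z_{\xi_0}$.

**Lemma 4.1.** *Write $\alpha=\alpha(W)$. There are holomorphic functions $I$ and $R$, with $|I|\asymp1$ and $R=O(1)$, and a number $\kappa=O(n+1)$, all independent of $\omega'$, such that*
$$X_{\omega'}-X_\omega=\alpha\big(zI+O(\theta^n)\big),$$
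$$B_{\omega'}-B_\omega=\alpha\big(z(\kappa\psi_\omega+R)+b(\omega')\psi_\omega+O(\theta^n)\big),$$
*where $b(\omega')=O(1)$ is a number. In particular, $S(W)\asymp\alpha(1+|\kappa|)$.*

*Proof.* Let $\alpha_j=\alpha(\omega_j\dots\omega_n)$. Use the subscript $j$ for the data of $\sigma^j\omega$, and a tilde for the data of $\sigma^j\omega'$.

Push the horizontal line at height $y$ forward from time $j$ to time $n$. Its graph and its normalized parameter are within $O(\theta^{n-j})$ of $Y_{\xi_0}$ and $\phi_{\xi_0}$. The normalizing factor is holomorphic in $y$ and has modulus $\asymp\alpha_j$. Hence
$$\tilde X_j-X_j=\alpha_j\big(zI_j+O(\theta^{n-j})\big),\qquad|I_j|\asymp1.$$
The case $j=0$ is the first formula.

Modulo constants, $B_j=B_{j+1}\circ g_j+\log g_j'$. For $j<n$, the map $g_j$ depends holomorphically on $X_j$, and $\tilde B_{j+1}-B_{j+1}=O(\theta^{n-j})$. Linearizing, we get modulo constants
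$$\tilde B_j-B_j=(\tilde B_{j+1}-B_{j+1})\circ g_j+\alpha_j\big(zR_j+O(\theta^{n-j})\big),\tag{4.1}$$
with $R_j$ bounded and independent of $\omega'$.

Write $\mu_j=\mu_j(\omega)$. If $F$ is holomorphic and bounded by $1$, then Taylor's formula in affine coordinates gives
$$F\circ g_{j-1}\circ\dots\circ g_0=\text{const}+O(|\mu_j|)\,\psi_\omega+O(|\mu_j|^2),$$
where the coefficient of $\psi_\omega$ is a number. Moreover,
$$|\mu_j|\alpha_j\asymp|a|^j\alpha\le\alpha.$$

Now iterate (4.1) up to $j=n$. The terms $zR_j$ give the coefficient $\kappa=O(n+1)$ and a remainder $R=O(\sum|\mu_j|)=O(1)$. The error terms, together with $\tilde B_n-B_n=O(1)$, give a coefficient $b=O(\sum\theta^{n-j})=O(1)$. Their remainder, divided by $\alpha$, is $O(\sum|\mu_j|\theta^{n-j})$. This is $O(\theta^n)$ after increasing $\theta$. ∎

**Lemma 4.2 (Doubling).** *For admissible words $v,W,v'$ and a letter $i$,*
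$$S(vWv')\le C(1+|v|)(1+|v'|)\,\alpha(v)\alpha(v')S(W),\qquad S(Wi)\ge cS(W).$$
*For $\omega,\omega'\in[W]$, we have*
$$|\Theta(\xi,\omega')-\Theta(\xi,\omega)|\le CS(W).$$
*This difference changes by $O(\theta^mS(W))$ if $\xi$ is replaced by a past with the same last $m$ letters.*

*Proof.* Iterating (4.1) only $|v|$ times gives
$$S(vW)\le C(1+|v|)\alpha(vW)+C\alpha(v)S(W).$$

For extensions on the right, fix $\omega$. Lemma 4.1 gives
$$B_{\omega'}-B_\omega=\kappa_n\,(X_{\omega'}-X_\omega)(0)\,\psi_\omega+O(\alpha)\qquad\text{on }[\omega_0\dots\omega_n],$$
where $\kappa_n=\kappa/I(0)$. For large $n$, some $\omega'\in[\omega_0\dots\omega_{n+1}]$ has $|(X_{\omega'}-X_\omega)(0)|\asymp\alpha$. Comparing the formulas for $n$ and $n+1$ gives $|\kappa_{n+1}-\kappa_n|\le C$. For small $n$ this bound is trivial. Since $S\asymp\alpha(1+|\kappa_n|)$, both inequalities for $S$ follow.

Finally, (2.2) is bounded and holomorphic in the functions $X,B,Y,A$. The last two claims follow from Cauchy's estimates. ∎

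### 4.2. Non-concentration

**Lemma 4.3 (NCP).** *Either every $Z_\xi$ lies in a line and all unstable multipliers are real, or there is $c>0$ such that every orthogonal projection of every $Z_\xi$ has diameter at least $c$.*

*Proof.* If the second alternative fails, then by compactness some $Z_\xi$ lies in a line. Each $Z_{\xi v}$ is an affine image of a subset of $Z_\xi$, and the pasts $\xi v$ are dense. So every slice lies in a line. At a periodic past, the slice is mapped into itself by an affine map with derivative $1/\lambda$. Hence $\lambda$ is real. ∎

In the second case we say that NCP holds.

**Proposition 4.4.** *There is $c>0$ such that the following hold for all sufficiently long words $W$. The suprema are over infinite pasts $\xi,\xi'$ and over $\omega,\omega'\in[W]$.*

1. *$\sup|\Delta|\ge cS(W)$.*
2. *Suppose that NCP holds and that some periodic point $p$ has $\lambda\bar\mu\ne1$. Then $\sup|\Re(e\Delta)|\ge cS(W)$ for every $e\in S^1$.*

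*Proof.* We prove (2) first. By Section 2.2 we may assume that the orbit of $p$ avoids the boundary of the partition. Suppose that $|W_k|\to\infty$ and
$$\sup|\Re(e_k\Delta)|=o(S(W_k)).$$
We pass to subsequences freely.

*Case 1: $|\kappa|\to\infty$.* By (2.2) and Lemma 4.1,
$$\Delta=-\alpha\kappa z\big(\psi_\omega(y_\xi)-\psi_\omega(y_{\xi'})\big)+O(\alpha),$$
where $y_\xi,y_{\xi'}$ are the heights of the crossings with the leaf $\omega$. Choose $\xi,\xi'$ so that the last factor is bounded below. Then use NCP to choose $z$. This gives $|\Re(e_k\Delta)|\ge c\alpha|\kappa|$, a contradiction.

*Case 2: $\kappa$ is bounded.* Then $\sup|\Re(e_k\Delta)|=o(\alpha(W_k))$. Prefix $W_k$ with the first $m_k$ letters of the code of $p$, followed by a connecting word of bounded length. By (2.4), the $o(\alpha)$ bound persists for the new words if $m_k\to\infty$ slowly enough. By Lemma 4.2, the new coefficient $\kappa$ is $O(m_k)$.

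The base leaves $\omega$ now converge to $W^s_{\rm loc}(p)$ at the rate $\theta^{m_k}$. Apply the shear that takes this leaf to $\{x=0\}$. It has Jacobian one, so it changes $\Theta$ only by a function of $\xi$.

Let $B$ and $\psi$ be the data of the limit leaf, with $\psi$ now normalized to vanish at $p$. At the crossing with this leaf, $P=-A_\xi'$ and $D=Y_\xi'$. The derivative of (2.2) with respect to $X$, at $X=0$ and in the direction $I$, is therefore
$$IP-(IB'+I')D.$$
By Montel's theorem, we may assume that the functions $I$ and $R$ of Lemma 4.1 converge; the limit of $I$ has no zeros. Since $m_k\theta^{m_k}\to0$, we obtain
$$\frac{\Theta(\xi,\omega')-\Theta(\xi,\omega)}{\alpha}=z\,\Xi+b_k\psi+b_k'+o(1),\qquad\Xi=IP-(IB'+I')D-R,\tag{4.2}$$
uniformly in $\xi$. Here $b_k,b_k'$ are numbers depending on $\omega'$, and $\Xi,\psi$ are evaluated at the crossing of $\xi$ with the limit leaf. These crossings fill a neighborhood of $p$ in $K$.

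By assumption, the real part of $e_k$ times the left side of (4.2) is constant in $\xi$, up to $o(1)$. So the distance from $\Re(e_kz\Xi)$ to the finite-dimensional space spanned by $1,\Re\psi,\Im\psi$ tends to zero. By NCP, we can choose two sequences of $\omega'$ for which the limits of $e_kz$ are linearly independent over $\mathbb R$. Hence
$$\Xi=c_0+c_1\psi+c_2\bar\psi.$$

Use $y=\psi$ as the coordinate on the leaf. Then $P\equiv h(y)\bar y$ modulo $\mathcal M$, where $h$ is a constant multiple of $1/I$. If $h=0$, this contradicts Theorem 3.1. So $h(0)\neq0$.

Apply (3.1) to the return map at $p$. It shows that $\mathcal M$ is preserved by $y\mapsto\mu y$, and that $P(\mu y)\equiv h_1(y)P(y)$ with $h_1$ holomorphic and $h_1(0)=1/\lambda$. Therefore
$$\big(\bar\mu\,h(\mu y)-h_1(y)h(y)\big)\,\bar y\in\mathcal M.$$
The holomorphic factor equals $h(0)(\bar\mu-1/\lambda)\ne0$ at the origin. So $\bar y\in\mathcal M$, and hence $P\in\mathcal M$. This again contradicts Theorem 3.1.

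For (1), repeat the argument without taking real parts, using any periodic point whose orbit avoids the boundary. In Case 1 we need only that $Z_{\xi_0}$ has diameter bounded below. In Case 2, formula (4.2) gives $\Xi=c_0+c_1\psi$, so $P\in\mathcal M$. ∎

Suppose the multipliers are not collinear. Then NCP holds by Lemma 4.3. Also, $\lambda\bar\mu=\bar a^{\,n}\lambda/\bar\lambda$ is not always $1$. So part (2) applies.

If the multipliers are collinear, then $\Delta$ is real, and part (1) gives the conclusion of part (2) for $e=\pm1$.

Finally, let $|a|<1$. Then $\lambda\bar\mu\ne1$ automatically. If $\Delta$ is real, part (2) with $e=i$ shows that NCP fails. So collinearity implies that the slices lie in lines. This in turn implies that the multipliers are real, and real multipliers are collinear. This proves the last assertion of Theorem 1.1.

## 5. Spectral bounds for transfer operators

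### 5.1. Setup

Let $\Re s$ range over a compact neighborhood of $\delta$. All constants below are uniform in $\Re s$.

Normalize the potential $-\Re s\log|c|$ to a cohomologous potential $\varphi$, after subtracting its pressure. Its transfer operator $L$ then satisfies $L1=1$ and preserves the Gibbs measure $\nu$. Up to conjugation by the positive eigenfunction,
$$\mathcal L_{s,\ell}=e^{\Pr(\Re s)}L_\chi,\qquad L_\chi h=L(\chi(c)h),\qquad\chi(u)=e^{iQ\Re(e\log u)},$$
where $e=-(\Im s+i\ell)/Q$. For allowed $\ell$, the lower bound in Proposition 4.4(2) holds for this $e$.

Put
$$\mathsf d(W)=QS(W)+\theta^{|W|},$$
and let $\mathsf d(\omega,\omega')$ be its value on the longest common prefix. By Lemma 4.2, there are $C_0\ge1$ and $c_0\in(0,1)$, independent of $Q$, with
$$\mathsf d(vWv')\le C_0\theta^{|v|+|v'|}\mathsf d(W),\qquad\mathsf d(Wi)\ge c_0\mathsf d(W).$$
We may also assume that, for every finite past $v$, the variations of $\varphi_{|v|}(v\,\cdot)$ and $Q\Theta(v,\cdot)$ between $\omega$ and $\omega'$ add up to at most $C_0\mathsf d(\omega,\omega')$.

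Put $E=8C_0$. Let $\mathcal C$ be the set of pairs $(h,H)$ of continuous functions with $H>0$ and $|h|\le H$, such that
$$|h(\omega')-h(\omega)|,\ \ |H(\omega')-H(\omega)|\ \le\ E\,\mathsf d(\omega,\omega')H(\omega)\qquad\text{whenever }\mathsf d(\omega,\omega')\le1/E.$$
If $\|h\|_\theta\le1$, then $(h,1)\in\mathcal C$.

### 5.2. Construction of the Dolgopyat operators

**Proposition 5.1.** *There are $N$, $Q_0$ and $\eta_0>0$ with the following property. If $\ell$ is allowed, $Q\ge Q_0$ and $(h,H)\in\mathcal C$, then there is $H'$ such that*
$$(L_\chi^Nh,H')\in\mathcal C,\qquad\int H'^2\,d\nu\le(1-\eta_0)\int H^2\,d\nu.$$

*Proof.* Put $\epsilon_0=1/(10C_0E)$. Partition $\Sigma^+$ by the minimal words $W$ with $\mathsf d(W)\le\epsilon_0$. For large $Q$ these words are long, and $QS(W)\ge c_0\epsilon_0/2$. Any two points of $[W]$ have $\mathsf d\le1/(10E)$.

By Proposition 4.4 and Lemma 4.2, there is $\gamma>0$ with the following property. For all large $N$ and each such $W$, there are pasts $v_1,v_2$ of length $N$ and points $\omega^1,\omega^2\in[W]$ such that
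$$\gamma\le|\Psi(\omega^1)-\Psi(\omega^2)|\le\tfrac12,\qquad\Psi=Q\,\Re\big(e(\Theta(v_1,\cdot)-\Theta(v_2,\cdot))\big).$$
Fix $N$ so large that also $\vartheta:=C_0\theta^N\le\gamma/100$.

For a past $v$ of length $N$, write
$$F_v(\omega)=\big(e^{\varphi_N}\chi(c_N)h\big)(v\omega),\qquad H_v(\omega)=\big(e^{\varphi_N}H\big)(v\omega).$$
By (2.3), between points with $\mathsf d\le1/E$, both functions vary by at most
$$(2C_0+2E\vartheta)\,\mathsf d\,H_v\le3C_0\,\mathsf d\,H_v.\tag{5.1}$$
On $[W]$, the functions $h(v\,\cdot)$ and $H(v\,\cdot)$ vary by at most $\vartheta H(v\omega^1)$.

We claim that there are a subcylinder $Z_W\subset[W]$, of relative depth at most a constant $m$, and an index $i\in\{1,2\}$, such that
$$|F_{v_1}+F_{v_2}|\le H_{v_1}+H_{v_2}-\eta H_{v_i}\quad\text{on }Z_W.\tag{5.2}$$
Here $\eta>0$ is a constant.

If $|h(v_i\omega^1)|\le\frac12H(v_i\omega^1)$ for some $i$, then $|F_{v_i}|\le\frac34H_{v_i}$ on $[W]$, and the claim holds.

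Otherwise, the arguments of $h(v_1\cdot)$ and $h(v_2\cdot)$ stay within $3\vartheta$ of their values at $\omega^1$. By (2.3) and the choice of $\Psi$, the angle between $F_{v_1}$ and $F_{v_2}$ is then at least $0.47\gamma$ at one of the points $\omega^1,\omega^2$. Choose $m$ with $2C_0^2\theta^m\epsilon_0\le\gamma/10$. The angle is at least $\gamma/4$ on the subcylinder $Z_W$ of relative depth $m$ containing that point. There,
$$|F_{v_1}+F_{v_2}|\le H_{v_1}+H_{v_2}-\frac{\gamma^2}{160}\min(H_{v_1},H_{v_2}).$$
By (5.1), the ratio $H_{v_1}/H_{v_2}$ varies by a factor of at most $2$ on $[W]$. This proves the claim.

Decrease $\eta$ so that $\eta\le\min(\frac14,c_0^{m+1}\epsilon_0)$. Let $\beta=1-\eta$ on the cylinders $v_iZ_W$ selected in (5.2), and let $\beta=1$ elsewhere. Define
$$H'=L^N(\beta H).$$
Then $|L_\chi^Nh|\le H'$.

If $\beta(v\omega)\ne\beta(v\omega')$, the common prefix of $\omega$ and $\omega'$ is a proper prefix of the word defining some $Z_W$. In that case $\mathsf d(\omega,\omega')\ge c_0^{m+1}\epsilon_0\ge\eta$. So $\beta(v\,\cdot)$ varies by at most $\mathsf d$. By (5.1), both $F_v$ and $\beta(v\,\cdot)H_v$ vary by at most
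$$5C_0\,\mathsf d\,H_v\le E\,\mathsf d\,\beta(v\,\cdot)H_v.$$
Summing over $v$ gives $(L^N_\chi h,H')\in\mathcal C$.

By Cauchy–Schwarz, $H'^2\le L^N(H^2)\,L^N(\beta^2)$. The last factor is at most $1$ everywhere, and at most $1-\eta e^{-N\|\varphi\|_\infty}$ on each $Z_W$. The function $L^N(H^2)$ varies by a bounded factor on $[W]$. The Gibbs property gives $\nu(Z_W)\ge c\,\nu[W]$. Integrate over each $[W]$, sum, and use $\int L^N(H^2)\,d\nu=\int H^2\,d\nu$. ∎

### 5.3. Proof of Theorem 2.1

Iterating Proposition 5.1 from $(h,1)$ gives
$$\|L_\chi^nh\|_{L^1(\nu)}\le C\rho_1^n\|h\|_\theta,\qquad\rho_1<1.$$
We also have the Lasota–Yorke inequality
$$\|L_\chi^nh\|_\theta\le CQ\|h\|_\infty+C\theta^n\|h\|_\theta.$$
The spectral gap of $L$ now yields
$$\|L_\chi^{2n}h\|_\infty\le\big\|L^n|L_\chi^nh|\big\|_\infty\le\|L_\chi^nh\|_{L^1(\nu)}+C\rho_2^n\|L_\chi^nh\|_\theta\le CQ\rho_3^n\|h\|_\theta,$$
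with $\rho_2,\rho_3<1$. One more application of the Lasota–Yorke inequality gives $\|L_\chi^n\|_\theta\le CQ^2\rho_4^n$, with $\rho_4<1$. Since $\Pr(\delta)=0$, the factor $e^{n\Pr(\Re s)}$ is absorbed when $\Re s$ is close to $\delta$. ∎

## 6. Zeta functions and counting estimates

The remaining deductions are standard; compare [PP, PS, OW]. Throughout, $\ell$ is allowed. Let $Z_n(s,\ell)$ be the sum of $|c_n|^{-s}(c_n/|c_n|)^\ell$ over the fixed points of $\sigma^n$.

*Proof of Theorem 1.3.* For each word $w$ of length $j\le n$, fix $\omega_w\in[w]$. The fixed points of $\sigma^n$ in $[w]$ correspond to the $\sigma^n$-preimages of $\omega_w$ in $[w]$. Corresponding points share their first $n+j$ letters. Hence
$$Z_n(s,\ell)=\sum_{|w|=j}\mathcal L_{s,\ell}^n1_{[w]}(\omega_w)+O\big((1+Q)\theta^je^{n\Pr(\Re s)}\big).\tag{6.1}$$
Take $j$ to be a small multiple of $n$. Theorem 2.1 then gives $|Z_n|\le CQ^2\rho^n$, with a new $\rho<1$, for $Q\ge Q_0$ and $\Re s>\delta-\epsilon$.

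Next let $\Re s=\delta$ and $0<Q\le Q_0$. If the spectral radius of $\mathcal L_{s,\ell}$ were $1$, then $\chi(c)$ would be cohomologous to a constant [PP, Chapter 4]. The same would then hold for every power of $\chi$, contradicting Theorem 2.1. So the spectral radius is less than $1$. This persists in a neighborhood, and (6.1) again gives exponential decay of $Z_n$.

Near $(s,\ell)=(\delta,0)$, the simple leading eigenvalue produces a simple pole of the symbolic zeta function $\exp\sum_nZ_n/n$ [PP, Chapter 5]. By compactness, this function has the properties claimed in Theorem 1.3.

It remains to compare the symbolic and geometric products. Orbits that avoid the boundary of the Markov partition correspond bijectively to their codes, with the same multipliers. The codes of the other periodic orbits omit a fixed word, so they lie in a proper subshift, which has strictly smaller pressure. The Euler factors of these orbits and of their codes therefore converge absolutely on a half plane $\Re s>\delta-\epsilon$, uniformly in $\ell$. ∎

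*Proof of Theorem 1.1.* The bounds above and Cauchy's estimate give
$$\zeta'(s,\ell)/\zeta(s,\ell)=O\big((1+|\ell|)^2(1+|\Im s|)^2\big)$$
on $\Re s\ge\delta-\epsilon$, away from the pole, after decreasing $\epsilon$.

Let $h$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $1+t^{-\eta}$, with Mellin transform $O(t^{3\eta}|s|^{-4})$. Shifting the contour in the Mellin inversion formula gives
$$\sum_{\hat p\in\mathcal P,\ k\ge1}\log|\lambda|\,\Big(\frac\lambda{|\lambda|}\Big)^{k\ell}h\Big(\frac{|\lambda|^k}t\Big)=1_{\ell=0}\,\frac{t^\delta}\delta+O\big(t^{\delta-\eta}+(1+|\ell|)^2t^{\delta-\epsilon+3\eta}\big).$$
For $\ell=0$ the terms are positive. This bounds the cost of removing the cutoff, for every $\ell$. The terms with $k\ge2$ contribute $O(t^{\delta/2}\log t)$. Take $\eta=\epsilon/4$ and sum by parts. For some $\epsilon'>0$,
$$\sum_{|\lambda(\hat p)|<t}\big(\lambda(\hat p)/|\lambda(\hat p)|\big)^\ell=1_{\ell=0}\operatorname{Li}(t^\delta)+O\big((1+|\ell|)^2t^{\delta-\epsilon'}\big).$$
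The case $\ell=0$ is part (1). Part (2) follows from the Erdős–Turán inequality, using the frequencies $|\ell|\le t^{\epsilon'/3}$. The last assertion was proved at the end of Section 4. ∎

Corollary 1.2 follows by applying Theorem 1.1 to annuli and annular sectors of relative size $t^{-\epsilon''}$, where $2\epsilon''$ is smaller than the power saving.

**Remark.** Suppose that the multipliers are collinear. Then $(\lambda/|\lambda|)^{2k}=e^{2ikn\vartheta}$ on orbits of period $n$. Choose $k\to\infty$ with $e^{2ik\vartheta}\to1$. The leading eigenvalue then gives poles of $\zeta(s,2k)$ that converge to $\delta$. So the conclusions of Theorem 1.3(2) and Theorem 1.1(2) both fail in this case.
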